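Claude

*Autonomous unpublished manuscript*

Running head: Functions on the generic curve · December 2026

Math. Subj. Class.: 14H30, 14H10, 14G17, 20B15

# Wildly ramified functions on the generic curve

**Abstract.** In characteristic $p>0$, the generic curve of large genus $g$ can be parametrized by radicals, Artin–Schreier roots and equations of degree at most $d$ if and only if $g\le 2d-2$. This follows from a restriction on its indecomposable functions that holds for arbitrary wild ramification. Their monodromy group is alternating or symmetric, unless it has a non-abelian composition factor of permutation degree at least $\exp(cg^{1/10})$. The main tool is a bound for the number of moduli of a cover with primitive monodromy.

**Introduction.**

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. A separable map $f:X\to\mathbf P^1$ of degree $n$ from a curve of genus $g$ has a monodromy group $G\subseteq S_n$, which is primitive precisely when $f$ is indecomposable. We call $f$ *full* if $G\supseteq A_n$. The *number of moduli* $\mu$ of a curve, a map or an abelian variety is the least transcendence degree over $\mathbf F_p$ of a field over which it has a model. A curve of genus $g\geq2$ is *generic* if $\mu(X)=3g-3$.

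In answer to a question of Enriques, Zariski [Za] showed that the generic complex curve of genus $g>6$ has no function with solvable monodromy. Work of Guralnick with Neubauer, Magaard and Shareshian ([GN], [GM], [GS]) strengthened this: for $g\ge4$, all its indecomposable functions are full. These proofs start from the fact that a tame cover has no more moduli than branch points.

In characteristic $p$, Guralnick [Gu] restricted the composition factors that occur in a fixed genus. Bouw and Wewers [BW1] constructed tame functions with group $A_n$ on the generic curve, and asked for the dimension of the image of a tame Hurwitz space in $M_g$ ([BW2], Problem 1.2). We know of no published counterpart of the complex theorems that allows wild ramification.

Indeed, their starting point is false for wild covers. The polynomials
$$x^{(p^r-1)/(p-1)}+\sum_{0<i<r}a_i\,x^{(p^i-1)/(p-1)}$$
are branched only over $0$ and $\infty$. Yet they have about $r$ moduli, and in general their monodromy group is the primitive group $\mathrm{PGL}_r(\mathbf F_p)$ (cf. [Ab]). Our first result limits the number of such moduli.

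**Theorem A.** *There is an absolute constant $K$ with the following property. If $f:X\to\mathbf P^1$ is separable, indecomposable and not full, and $g\le3n$, then*
$$\mu(f)\le K\Big(1+\frac g{\sqrt n}\Big)\log^2 n .$$

By the example, the right-hand side must grow at least like $\log n$, even for $g=0$. For the generic curve we obtain the following. The *degree* of a non-abelian simple group is the least index of a proper subgroup.

**Theorem B.** *There are absolute constants $g_0$ and $c>0$ with the following property. Let $X$ be generic of genus $g\ge g_0$, and let $f:X\to\mathbf P^1$ be separable and indecomposable. Then $f$ is full in each of the following cases:*

*(i) $n\le\exp(c\sqrt g)$;*

*(ii) $n$ is arbitrary, and all non-abelian composition factors of $G$ have degree at most $\exp(cg^{1/10})$.*

Call $X$ *$d$-solvable* if, for some non-constant $x\in k(X)$, the field $k(X)$ is contained in a finite tower over $k(x)$ in which each step adjoins a radical, adjoins a root of $y^p-y=a$, or has degree at most $d$. Theorem B settles, in large genus, the problem of Enriques and Zariski for equations of bounded degree.

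**Theorem C.** *In every characteristic $p$, the generic curve of genus $g\ge g_0$ is $d$-solvable if and only if $g\le2d-2$.*

The proofs use the classification of finite simple groups, through the results quoted in 3.1 and 4.1. We have not computed $g_0$. We also do not obtain the complete analogue of the complex theorem, since simple groups of degree above $\exp(cg^{1/10})$ are not excluded. They are what remains of the

**Conjecture.** *Every separable indecomposable function on the generic curve of large genus is full.*

In Section 1 we count the parameters of a local extension and reduce the global count to the local one. Section 2 refines the local count for a permutation action, and Section 3 proves Theorem A. Counting parameters no longer suffices when $n$ is very large. In that case we treat non-abelian normal subgroups by character estimates (Section 4), and abelian ones by Prym varieties (Section 5). Theorems B and C are proved in Section 6.

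## 1. Conductors and fields of definition

**1.1 Conventions.** Curves are smooth, projective and connected, and covers are separable. The subfields $k_0,k_1$ of $k$ are always algebraically closed. We write $a\ll b$ if $a\le Kb$ for an absolute constant $K$, and "large" means larger than an absolute constant. No constant depends on $p$.

**1.2 Riemann's count.** Let $f:X\to C$ be a cover of degree $n\geq2$ between curves of genera $g$ and $h$. Its different has degree $b=2g-2-n(2h-2)$. The deformations of $f$ with fixed target have tangent space $H^0(X,f^*T_C/T_X)$, of dimension $b$. Hence
$$\mu(f)\le\mu(C)+b.\tag{1}$$
If $g\ge2$, then $\mathrm{Aut}(C)$ acts on such covers with finite stabilizers, and so
$$\mu(f)\le 3h-3+b=2g-2-(2n-3)(h-1).\tag{2}$$

Call $X$ *nearly generic* if $g\ge5$ and $\mu(X)\ge3g-6$. For such a curve, (2) forces $h=0$ and $n\ge(g-1)/2$. If $X$ is generic, it forces $n\ge g/2+1$.

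**1.3 Ramification groups.** Let $F=k((z))$, and let $L/F$ be finite Galois with group $I$ and wild inertia group $P$. We use the upper numbering $I^u$, where $I^u=I$ for $-1<u\le0$, and put $I^{v+}=\bigcup_{u>v}I^u$. The *last break* is the least $v\ge0$ with $I^{v+}=1$. For a subgroup $J\subseteq I$ and $v\geq0$, set
$$\psi_J(v)=\int_0^v[I:JI^u]\,du .$$
The integrand is the number of orbits of $I^u$ on $I/J$. Since the lower numbering is compatible with subgroups, we have $J\cap I^v=J^{\psi_J(v)}$ ([Se], IV).

**1.4 The measure $\nu$.** Let $Y\to C$ be a Galois cover with group $G$. For each branch point $y$ choose an inertia group $I_y$, with last break $u_y$. Define a positive measure $\nu=\sum_y\nu_y$ on $G-\{1\}$ by
$$\int\phi\,d\nu_y=\int_{-1}^\infty\frac1{|I_y^u|}\sum_{1\ne x\in I_y^u}\phi(x)\,du .$$
The mass of $\nu_y$ is at least $(1+u_y)/2$.

The Artin conductor of a character $\chi$ has degree $\int(\chi(1)-\mathrm{Re}\,\chi)\,d\nu$. By [Se], VI.4, a non-trivial irreducible $\chi$ therefore occurs in the $\ell$-adic cohomology $H^1(Y)$ with multiplicity
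$$\chi(1)\Big(2g(C)-2+\int\Big(1-\frac{\mathrm{Re}\,\chi}{\chi(1)}\Big)d\nu\Big).\tag{3}$$

For a $G$-set $\Omega$, let $\sigma_\Omega(x)$ be the proportion of points moved by $x$. If $\Omega=G/H$, the Riemann–Hurwitz formula reads
$$2g(Y/H)-2=|\Omega|\Big(2g(C)-2+\int\sigma_\Omega\,d\nu\Big).\tag{4}$$
As in [Gu], pointwise inequalities between such functions give inequalities between genera.

**1.5 Local moduli.** Let $F_0=k_0((z))$. Finite separable extensions of $F_0$ are given by Eisenstein polynomials. So the map of absolute Galois groups $\Gamma_F\to\Gamma_{F_0}$ is surjective and respects the ramification filtrations.

A finite separable extension of $F$ is *defined over $k_0$* if it comes from $F_0$. This property passes to subextensions, conjugates and composita. Let $\mu(L)$ be the least transcendence degree of a field over which $L$ is defined. Tame extensions have $\mu=0$.

The next proof uses the twisting action of Artin–Schreier classes on local covers, as in Pries [Pr], §2.

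**1.6 Proposition.** *In the notation of 1.3, let $U'\subseteq U$ be normal $p$-subgroups of $J$ with $U\cap I^{v+}\subseteq U'$. If $L^U$ is defined over $k_0$, then $L^{U'}$ is defined over a field $k_1\supseteq k_0$ with*
$$\mathrm{trdeg}(k_1/k_0)\le\lceil\psi_J(v)\rceil\,\log_p[U:U'].$$
*In particular $\mu(L)\le\lceil u\rceil\log_p|P|$, where $u$ is the last break.*

*Proof.* The field $L^J$ is defined over $k_0$. We may therefore replace $F$ by $L^J$, the group $I$ by $J/U'$, and $v$ by $\psi_J(v)$. Then $U$ is normal in $I$ and $U\cap I^{v+}=1$. This condition persists modulo any normal subgroup of $I$ contained in $U$. By induction we may thus assume that $U$ is a minimal normal subgroup. It is then elementary abelian and central in $P$.

Let $\rho:\Gamma_F\to I$ be the given surjection. Its reduction $\bar\rho$ modulo $U$ factors through $\Gamma_{F_0}$. Since $H^2(F_0,U)=0$, it has a lift $\rho_0:\Gamma_{F_0}\to I$. Then $\rho=\xi\rho_0$ for a cocycle $\xi$.

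Put $e=[I:P]$ and $s^e=z$. Artin–Schreier theory gives
$$H^1(F,U)=\bigoplus_{j>0,\ p\nmid j}\big(U\otimes_{\mathbf F_p}k\,s^{-j}\big)^{I/P}.$$
A class vanishes on $\Gamma_F^{v+}$ if and only if it involves only exponents $j\le ev$. Write $[\xi]=\sum c_js^{-j}$.

We claim that $c_j\in U\otimes k_0$ for $j>ev$. Let $\tau\in\mathrm{Aut}(k/k_0)$ act on $F$ coefficientwise, and extend it to $F^{\rm sep}$ so that it fixes $F_0^{\rm sep}$. The conjugate $\rho^\tau=\xi^\tau\rho_0$ is another lift of $\bar\rho$, and $[\xi^\tau]=\sum\tau(c_j)s^{-j}$.

On $\Gamma_F^{v+}$, both $\rho$ and $\rho^\tau$ have the same kernel as $\bar\rho$. So the restriction of $\xi^\tau-\xi$ to this group is one of the finitely many homomorphisms $\bar\rho(\Gamma_F^{v+})\to U$. For $j>ev$, the orbit of $c_j$ under $\mathrm{Aut}(k/k_0)$ is therefore finite. This proves the claim.

Any $e$ consecutive values of $j$ contribute at most $\dim U$ to the dimension of the direct sum. Hence the remaining $c_j$ have at most $\lceil v\rceil\dim U$ coordinates. Adjoin these to $k_0$ and take the algebraic closure $k_1$. Then $\xi$, and hence $\rho$, factors through $\Gamma_{k_1((z))}$. ∎

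The following is a weak form of the local-global principle for deformations (cf. [BM]).

**1.7 Proposition.** *Let $f:X\to\mathbf P^1$ be a cover, and let $x$ be the coordinate on $\mathbf P^1$. Let $L_y$ be the local extension of the Galois closure at the branch point $y$, taken with respect to $z=x-y$, or $z=1/x$ if $y=\infty$. Then*
$$\mu(f)\le\sum_y\big(1+\mu(L_y)\big).$$

*Proof.* Let $k_0$ contain the branch points and fields of definition of the $L_y$. By Krasner's lemma there is a Galois cover $W\to\mathbf P^1$, defined over $k_0$, whose completions above each $y$ contain $L_y$. The compositum of $W$ with the Galois closure of $f$ is étale over $W$. It is therefore defined over $k_0$ ([SGA1], X.1.8), and so are its subcovers. ∎

## 2. Moduli of a local permutation action

A $p$-subgroup of $S_D$ can have order exponential in $D$, and then the last assertion of 1.6 is too weak. We obtain a better bound when most inertia elements move either few points or almost all of them.

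**2.1 Lemma.** *Suppose that $I=\mathrm{Gal}(L/F)$ acts faithfully and transitively on a set $O$ of size $D$, and that $E=I^{v+}$ acts freely, where $v\geq0$. Put*
$$\psi=\int_0^v|I^u\backslash O|\,du .$$
*Let $w$ be the last break if $E\ne1$, and $w=0$ otherwise. Then*
$$\mu(L)\le\lceil\psi\rceil\log_pD+\big(\lceil\psi\rceil(1+\log_pD)+\lceil w\rceil\big)\log_p|E|\ \ll\ (1+\psi+w)\log^2D .$$

*Proof.* The second inequality holds because $|E|\le D$. For the first, note that $\psi_J(v)\le\psi$ whenever $J$ contains a point stabilizer.

We will use chains
$$J_0\subset J_1\subset\dots\subset J_r=PJ_0\tag{5}$$
in which each subgroup is maximal in the next. The group $J_{i+1}$ acts primitively on $V_i=J_{i+1}/J_i$, and its normal $p$-subgroup $P\cap J_{i+1}$ is transitive. The image of this subgroup is therefore regular and elementary abelian. Thus $V_i$ is an $\mathbf F_p$-vector space on which $P\cap J_{i+1}$ acts by translations, with kernel $P\cap J_i$, and on which $J_i$ acts linearly.

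We argue by induction on $|E|$. If $E=1$, take for $J_0$ a point stabilizer. Starting from the tame field $L^P$, apply 1.6 to
$$J=J_{i+1},\qquad U=P\cap J_{i+1},\qquad U'=P\cap J_i$$
for $i=r-1,\dots,0$. This costs at most $\lceil\psi\rceil\log_pD$ parameters. The conjugates of $L^{P\cap J_0}$ generate $L$, so this case is done.

Now let $E\neq1$. Choose a minimal normal subgroup $Z$ of $I$ inside $E$. It is elementary abelian and central in $P$. Let $N$ be the kernel of the action of $I$ on $\bar O=Z\backslash O$. We have $N\cap E=Z$, and the induction hypothesis applies to $L^N$.

Put $U_0=N\cap P$. Then $L^{U_0}=L^NL^P$ is defined over the same field as $L^N$. An element of $U_0$ preserves every $Z$-orbit and commutes with $Z$, so it acts on each orbit by a translation. This gives an $I$-equivariant embedding
$$U_0\subseteq\mathrm{Map}(\bar O,Z),$$
under which $Z$ becomes the group of constant functions. Every subgroup between $Z$ and $U_0$ meets $I^{v+}$ in $Z$, so 1.6 applies to the steps below.

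Take a chain (5) in which $J_0$ is the stabilizer of a point $x\in\bar O$. Let $U_i\subseteq U_0$ consist of the functions that are constant on every $I$-translate of the block $J_ix$. Each $U_i$ is normal in $I$.

*From $U_i$ to $U_{i+1}$.* Restriction to the block $J_{i+1}x$ maps $U_i$ to $\mathrm{Map}(V_i,Z)$. On this space $J_i$ acts through a group of order prime to $p$. So the subspace of affine functions has a $J_i$-stable complement $M$.

The largest translation-stable subspace of $Z\oplus M$ is $Z$. Otherwise its quotient by $Z$ would contain a non-zero vector fixed by the $p$-group of translations. Such a vector is a non-constant affine function, and $Z\oplus M$ contains none.

Let $U'\subseteq U_i$ be the preimage of $Z\oplus M$. It is normal in $J_i$, it has codimension at most $\dim V_i\cdot\dim Z$ in $U_i$, and its $I$-conjugates intersect in $U_{i+1}$. By 1.6 with $J=J_i$, passing from $L^{U_i}$ to $L^{U_{i+1}}$ costs at most $\lceil\psi\rceil\dim V_i\cdot\dim Z$ parameters.

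*From $U_r$ to $Z$.* Let $\gamma\in I$ generate $I/P$, and put
$$U'=\{\phi\in U_r:\phi(\gamma x)=\phi(x)\}.$$
This subgroup is normal in $J_r$, and its conjugates intersect in $Z$. The cost is at most $\lceil\psi\rceil\dim Z$.

*From $Z$ to $1$.* By 1.6 with $J=I$ and with $w$ in place of $v$, the cost is at most $\lceil w\rceil\dim Z$.

Since $\sum\dim V_i\le\log_pD$, adding these costs completes the induction. ∎

The next proof is a wild analogue of the "almost Galois" ramification found in the tame case ([GS]; [NZ], §7).

**2.2 Proposition.** *Let $I=\mathrm{Gal}(L/F)\ne1$ act faithfully on a set $\Delta$ of size $D$. Let $\nu$ be the local measure, write $\sigma=\sigma_\Delta$, and put*
$$\alpha=\int\sigma\,d\nu,\qquad\beta=D\int\sigma(1-\sigma)\,d\nu .$$
*Then $1+\mu(L)\ll(\alpha+\beta)(1+\alpha)\log^2D$.*

*Proof.* Call $x\in\Delta$ *regular at level $u$* if its stabilizer $I^u_x$ equals $I_y^u$ for more than $D/2$ points $y$. At most one subgroup of $I^u$ occurs in this way. The regular points form an $I$-stable set, which increases with $u$ and is eventually all of $\Delta$.

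Let $r(u)$ be the number of $I^u$-orbits of non-regular points, and let $b(u)$ be the mean of $\sigma(1-\sigma)$ on $I^u$. The symmetric difference of two distinct subgroups has at least half the size of either of them. Hence
$$2D^2b(u)=\sum_{x,y}\frac{|I^u_x\,\triangle\,I^u_y|}{|I^u|}\ \ge\sum_{x\text{ non-regular}}\frac D2\cdot\frac{|I_x^u|}{2|I^u|}=\frac D4\,r(u).$$
It follows that $\int_{-1}^\infty r(u)\,du\le8\beta$.

For an $I$-orbit $O$, let $v_O$ be the infimum of the levels $u>0$ at which $O$ is regular. The image of $I^{v_O+}$ acts freely on $O$. So 2.1 applies to the field cut out by $O$, with invariants $\psi_O$ and $w_O$. By the last inequality,
$$r(0)+\sum_O\psi_O\le8\beta .$$
The orbits that are regular at level $0$ are mutually isomorphic. Therefore $L$ is the compositum of the fields cut out by at most $1+8\beta$ orbits.

Suppose that $w=w_O>0$. Then $O$ is regular at level $w$, and $I^w$ acts non-trivially on it. So at least half of the elements of $I^w$ move more than half of $\Delta$. The mean of $\sigma$ on $I^u$ equals $1-|I^u\backslash\Delta|/D$, which is non-increasing in $u$. It is thus at least $1/4$ for $u\le w$, and $w\le4\alpha$.

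Summing the bounds of 2.1 gives $\mu(L)\ll(1+\beta)(1+\alpha)\log^2D$. Finally, $\sigma+D\sigma(1-\sigma)\ge1$ on $I-\{1\}$, so $\alpha+\beta\ge1/2$. ∎

## 3. Proof of Theorem A

**3.1 Cameron groups.** A primitive group $G$ on a set $\Omega$ of size $n$ is a *Cameron group* if
$$A_m^t\subseteq G\subseteq S_m\wr S_t,\qquad m\ge5,$$
and $\Omega$ is the set of $t$-tuples of $r$-element subsets of $\{1,\dots,m\}$, where $1\le r\le m/2$. Every other primitive group satisfies
$$\sigma_\Omega(x)\ge\tfrac13\quad(x\ne1),\qquad\log|G|\ll\log^2n,\tag{6}$$
by [BG], Corollary 2, and [Ma], Theorem 1.1.

A Cameron group also acts faithfully and transitively on $\Delta=\{1,\dots,m\}\times\{1,\dots,t\}$. Following [GS], we compare the two actions.

**3.2 Lemma.** *Let $G$ be a Cameron group with $(r,t)\ne(1,1)$, and write $\sigma=\sigma_\Delta$. Then*
$$\sigma_\Omega\ge\sigma+\tfrac13\sigma(1-\sigma)-4\sigma/m .$$

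*Proof.* First let $t=1$. We prove the inequality with $2\sigma/m$ in place of $4\sigma/m$. Let $x$ have support $S$, of size $s=\sigma m\ge2$. A random $r$-set meets $S$ in a proper non-empty subset with probability
$$\pi_r=1-\frac{\binom{m-r}s+\binom rs}{\binom ms}.$$
By convexity, $\pi_r\ge\pi_2$. Moreover $\pi_2\ge\frac32\sigma$ if $s=2$, and $\pi_2\ge\sigma(2-\sigma)$ if $s\ge3$. For $s\le3$ no proper non-empty subset of $S$ is invariant, and we are done.

Let $s\ge4$. A proper non-empty invariant subset of $S$ has size $j$ with $2\le j\le s-2$. Exchanging one of its points for a point of its complement in $S$ gives $j(s-j)\ge2(s-2)$ sets. Each of these meets exactly two cycles of $x$ in a proper non-empty subset. So it is not invariant, and it arises from at most two invariant sets. The proportion of invariant $j$-subsets of $S$ is therefore at most $1/(s-1)$. Hence
$$\sigma_\Omega\ge\sigma(2-\sigma)-\frac{2\sigma(1-\sigma)+\sigma^2}{s-1}\ge\sigma+\tfrac13\sigma(1-\sigma)-\frac{4\sigma}{3m}.$$

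Now let $t\ge2$. It suffices to show that $\sigma_\Omega\ge(1-2/m)\,\sigma(2-\sigma)$. If $x$ permutes the $t$ coordinates non-trivially, then $\sigma_\Omega\ge1-1/m$, which is enough.

Otherwise, suppose that $x$ moves a proportion $\sigma_i$ of the letters in the $i$-th coordinate. By the first part it moves a proportion at least $(1-2/m)\sigma_i$ of the $r$-sets there; for $r=1$ this is trivial. The inequality of arithmetic and geometric means gives
$$1-\sigma_\Omega\le\big(1-(1-2/m)\sigma\big)^t\le\big(1-(1-2/m)\sigma\big)^2,$$
which is again enough. ∎

**3.3 Proof of Theorem A.** Let $\Omega$ be a general fibre of $f$. By (4),
$$\int\sigma_\Omega\,d\nu=2+\frac{2g-2}n\le8 .$$
If $G$ is not a Cameron group, then (6) gives $\sum_y(1+u_y)\le48$. By 1.6 and 1.7 we get $\mu(f)\ll\log|G|\ll\log^2n$.

Let $G$ be a Cameron group. Since $f$ is not full, 3.2 applies. Put $D=mt$, and let $\alpha$ and $\beta$ be the sums over all branch points of the invariants in 2.2.

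Lemma 3.2 implies $\sigma_\Omega\ge\sigma_\Delta/5$, so $\alpha\le40$. Formula (4) for $\Delta$ gives $\alpha\ge2-2/D$. Integrating 3.2, we find
$$\frac\beta{3D}\le\frac{2g}n+\frac2D+\frac{160}m,\qquad\text{so}\qquad\beta\ll t+\frac{gD}n .$$
By 1.7 and 2.2,
$$\mu(f)\ll(t+gD/n)\log^2D .$$
Since $n\ge\max\big(\binom m2,m^t\big)$, we have $D\ll\sqrt n$ and $t\log^2D\ll\log^2n$. ∎

**3.4 Corollary.** *Let $X$ be nearly generic of large genus $g$. If $f:X\to\mathbf P^1$ is indecomposable and not full, then $\log n\gg\sqrt g$.*

*Proof.* By 1.2 we have $n\ge(g-1)/2$. So Theorem A applies, and $K\log^2n\le\sqrt n$. Thus $3g-6\le K\log^2n+g$. ∎

## 4. Non-abelian normal subgroups

**4.1 Character estimates.** Let $T$ be a non-abelian simple group of degree $m$. We use three results.

(a) (Liebeck–Shalev [LS], Theorem 1.1.) The sum $\sum\theta(1)^{-2}$ over the irreducible characters of $T$ is bounded independently of $T$.

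(b) (Gluck [Gl].) There is an absolute $\gamma<1$ such that $|\theta(y)|\le\gamma\,\theta(1)$ whenever $T$ is of Lie type, $\theta$ is irreducible and non-trivial, and $y\ne1$.

(c) (Roichman [Ro].) There are absolute constants $0<q<1$ and $b>0$ such that, for $m>4$, every partition $\lambda$ of $m$ and every $y\in S_m$ moving $s$ letters,
$$|\chi_\lambda(y)|\le\chi_\lambda(1)\,\max(q,\lambda_1/m,\lambda_1'/m)^{bs}.$$

Fix a large $m_0$, and call $T$ *large alternating* if $T=A_m$ with $m\ge m_0$. After increasing $\gamma$, (b) holds for all the other simple groups. By (6), these also satisfy $\log|T|\ll\log^2m$.

We define the *length* $|a|$ of an automorphism $a$ of $T$. If $T$ is large alternating, it is the proportion of letters moved by $a\in S_m$. Otherwise it is $1$ for $a\ne1$, and $0$ for $a=1$.

**4.2 Lemma.** *There is an absolute $c_1>0$ with the following property. Let $\pi$ be an irreducible unitary representation of $T$ with character $\theta$. Let $A$ be a unitary operator with $A\pi(z)A^{-1}=\pi(a(z))$ for all $z\in T$. Then*
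$$\frac{|\mathrm{tr}\,A|}{\theta(1)}\le\theta(1)^{-c_1|a|/\log^2m}.$$

*Proof.* We may assume that $a$ and $\theta$ are non-trivial. Suppose that $T$ is not large alternating. Schur's lemma gives
$$\frac{|\mathrm{tr}\,A|^2}{\theta(1)^2}=\frac1{|T|}\sum_{z\in T}\frac{\theta(a(z)z^{-1})}{\theta(1)}\le\frac{1+\gamma}2,$$
since $a$ fixes at most half of $T$. As $\log\theta(1)\ll\log^2m$, the claim follows.

Let $T$ be large alternating, with $\theta$ a constituent of $\chi_\lambda$. Put $j=m-\max(\lambda_1,\lambda_1')$. Then $\chi_\lambda(1)\le m^j$, and (c) gives
$$|\chi_\lambda(a)|/\chi_\lambda(1)\le e^{-c_2j|a|}$$
for an absolute $c_2>0$. This proves the claim whenever the left-hand side equals $|\mathrm{tr}\,A|/\theta(1)$.

The only other case is that $\lambda=\lambda'$ and the cycle lengths of $a$ are the principal hook lengths $h_i$ of $\lambda$. Then $\chi_\lambda(a)=\pm1$, so the last inequality shows that $\log\theta(1)\gg m$. On the other hand,
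$$|\theta(a)|\le\tfrac12\Big(1+\sqrt{\textstyle\prod h_i}\Big)\le m^{\sqrt m}.$$
Thus $|\theta(a)|\le\theta(1)^{1/2}$ if $m_0$ is large. ∎

**4.3 Proposition.** *Let a finite group $G$ act faithfully on a curve $Y$. Let $N\cong T^t$ be a normal subgroup, with $T$ non-abelian simple of degree $m$. If $H\subseteq G$ and $Y/H$ has genus $g$, then*
$$\log[N:N\cap H]\ll\log^5\big(mt(g+1)\big).$$

*Proof.* Put $\Lambda=\log(mt(g+1))$ and $n=[N:N\cap H]$. We may assume that $n>1$. Let $\theta$ be an irreducible constituent of $\mathbf C[N/N\cap H]$ of maximal dimension $d\ge2$.

*Reduction to a bound for $d$.* Let $e=2+\log_2t$. By 4.1(a), the sum of the $(-e)$-th powers of the character degrees of $T$ is $1+O(1/t)$. The corresponding sum for $N$ is its $t$-th power, so it is bounded. Hence $N$ has $\ll d^e$ irreducible characters of degree at most $d$. Each of them contributes at most $d^2$ to $n$, so $\log n\ll\Lambda\log d$.

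It therefore suffices to derive a contradiction from the assumption that $\log d/\Lambda^4$ is large.

Choose an irreducible constituent of $\mathbf C[G/H]$ lying over $\theta$. By Clifford theory it is induced from an irreducible character $\chi$ of the stabilizer $G_1$ of $\theta$, and $\chi|_N$ is a multiple of $\theta$. Since $\dim H^1(Y)^H=2g$, Frobenius reciprocity shows that $\chi$ occurs at most $2g$ times in $H^1(Y)$. From now on, $\nu$ is the measure of the cover $Y\to C=Y/G_1$.

*The character $\chi$.* Write $N=\prod T_i$ and $\theta=\bigotimes\theta_i$. The weights $w_i=\log\theta_i(1)/\log d$ have sum $1$ and are constant on $G_1$-orbits. For $x\in G_1$, let $s_i(x)$ be the length of the automorphism that $x$ induces on $T_i$, or $1$ if $x$ does not normalize $T_i$. Put $s=\sum w_is_i$.

The space of $\chi$ is the tensor product of the spaces of the $\theta_i$ and a multiplicity space. The element $x$ acts by a tensor product of unitary maps, permuting the first $t$ factors. A cycle of length $l\ge2$ through $i$ contributes at most $\theta_i(1)^{1-l}\le\theta_i(1)^{-l/2}$ to the absolute value of the normalized trace. To the fixed factors we apply 4.2. After decreasing $c_1$ if necessary, we get
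$$|\chi(x)|/\chi(1)\le e^{-\kappa s(x)},\qquad\kappa=c_1\log d/\log^2m .$$
Put $\varepsilon=e^{-\kappa/7}$. By concavity,
$$1-\mathrm{Re}\,\chi/\chi(1)\ge(1-\varepsilon)\min(1,7s).\tag{7}$$

*Auxiliary curves.* We construct a function $\delta\le\min(1,7s)$ that is a convex combination of functions $\sigma_\Delta$. Here each $\Delta$ is a transitive $G_1$-set with $\log|\Delta|\ll\Lambda^2$, and the corresponding quotient of $Y$ has genus at least $2$.

Note that neither $A_7$ nor $T\times T$ acts faithfully on a curve of genus at most $1$. In genus $0$ this follows from Dickson's list of the finite subgroups of $\mathrm{PGL}_2(k)$. In genus $1$ the automorphism group is solvable.

Suppose that $T$ is large alternating. Let $\Delta_i$ consist of the ordered $7$-tuples of distinct letters of any one $G_1$-conjugate of $T_i$. Its size is at most $tm^7$. Permuting the entries gives a faithful action of $A_7$ on the corresponding curve. The function $\sigma_{\Delta_i}$ is at most $7$ times the mean of the $s_j$ over the orbit of $i$. So we take $\delta=\sum w_i\sigma_{\Delta_i}$.

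For the other groups $T$, our assumption on $d$ gives $w_i\le1/2$ for all $i$. For $i\ne j$, let $\Delta_{ij}$ be the set of cosets of the centralizer of $T_iT_j$ in $G_1$. Since $T$ is generated by two elements,
$$|\Delta_{ij}|\le t^2|\mathrm{Aut}\,T|^2\le t^2|T|^4 .$$
The group $T_i\times T_j$ acts faithfully on the corresponding curve. The function $\sigma_{\Delta_{ij}}$ is at most the sum of the orbit means of $s_i$ and $s_j$. We average over $i\ne j$ with weights proportional to $w_iw_j$. Since $\sum_{i\ne j}w_iw_j\ge1/2$, the result satisfies $\delta\le4s$.

In both cases, (4) gives
$$2g(C)-2+\int\delta\,d\nu\ge\eta,\qquad\text{where }0<\eta\le1,\quad\log(1/\eta)\ll\Lambda^2 .$$

*Conclusion.* Since $\log d/\Lambda^4$ is large, we have $\varepsilon\le\eta/6$. Using (3), (7) and $\chi(1)\ge d$, we obtain
$$\frac{2g}d\ge2g(C)-2+(1-\varepsilon)\int\delta\,d\nu\ge(1-\varepsilon)\eta-2\varepsilon\ge\frac\eta2 .$$
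Hence $\log d\ll\Lambda^2$, a contradiction. ∎

## 5. Affine groups

For affine groups we count the moduli of the Jacobian instead of those of the cover. In characteristic $p$, isogenies can themselves have moduli, so we begin by bounding these.

**5.1 Lemma.** *Let $g\geq2$ and $\mu(X)=3g-3-e$. If $\mathrm{Jac}(X)$ is isogenous to $B$, then $\mu(X)\le\mu(B)+e^2$.*

*Proof.* The locus of curves of $p$-rank at most $g-i$ has codimension $i$ in $M_g$ ([FG], Theorem 2.3). So the local-local part $\mathcal G$ of $B[p^\infty]$ has dimension $e'\le e$ and height $2e'$.

Let $B$ be defined over $k_0$, and write $\mathrm{Jac}(X)=B/Q$. The étale and multiplicative parts of $Q$ are defined over $k_0$. The remaining part $Q'$ is a point of the $k_0$-scheme of finite subgroup schemes of $\mathcal G$ of a given order. By rigidity of isogenies, the tangent space of this scheme at $Q'$ injects into the space of first-order deformations of $\mathcal G/Q'$. That space has dimension $e'^2$.

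Thus $\mathrm{Jac}(X)$ is defined over a field $k_1$ with $\mathrm{trdeg}(k_1/k_0)\le e^2$. So is its polarization, and by Torelli's theorem so is $X$. ∎

**5.2 The Prym decomposition.** Let $f:X\to\mathbf P^1$ have Galois closure $Y$ and primitive group $G=A\rtimes H$, where $A$ is a vector space over a prime field $\mathbf F_\ell$ and $X=Y/H$. We allow $\ell=p$. For a hyperplane $W\subset A$ with stabilizer $H_W$, consider the cover
$$X_W=Y/(W\rtimes H_W)\longrightarrow C_W=Y/(A\rtimes H_W).$$
It has degree $\ell$, and its monodromy group lies in $\mathrm{AGL}_1(\mathbf F_\ell)$. Let $h$ be the genus of $C_W$, and $b$ the degree of the different. The Prym variety $B_W$ has dimension
$$g_W=(\ell-1)(h-1)+b/2 .$$

The space of functions of mean zero on $A$ is the direct sum of the corresponding spaces for the quotients $A/W$. By [KR], it follows that $\mathrm{Jac}(X)$ is isogenous to $\prod B_W$, where $W$ runs over representatives of the $H$-orbits. For $G=S_4$ this is the construction of Recillas [Re].

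**5.3 Proposition.** *If $\ell$ is odd and $X$ is nearly generic, then $g\le20$.*

*Proof.* We show that each $B_W$ is isogenous to an abelian variety with at most $9g_W/4$ moduli. Then 5.1 gives $3g-6\le9g/4+9$, as required.

If $g_W\le3$, take an isogenous principally polarized variety. It has at most $g_W(g_W+1)/2\le2g_W$ moduli.

Let $g_W\ge4$. If $h\ge1$, then (2) gives $\mu(B_W)\le3h-3+b\le2g_W$. If $h=0$ and $\ell=3$, it gives $\mu(B_W)\le2g_W+1\le9g_W/4$.

It remains to treat $h=0$ and $\ell\ge5$. Consider a branch point of $X_W\to C_W$, with local Galois extension $L$, last break $u$, and contribution $b'$ to $b$. We claim that
$$1+\mu(L)\le2b'/(\ell-1).$$
A non-trivial subgroup of $\mathrm{AGL}_1(\mathbf F_\ell)$ has at most $(\ell+1)/2$ orbits, so $b'\ge(1+u)(\ell-1)/2$. This settles the tame case.

If $L$ is wild and $\ell\ne p$, its group fixes a point and is therefore cyclic. The Artin–Schreier–Witt normal form has at most one coefficient for each pair $(i,j)$ with $p\nmid j$ and $p^ij\le u$. So $\mu(L)\le u$, and the claim holds.

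If $L$ is wild and $\ell=p$, then $b'=(1+u)(\ell-1)$, and $\mu(L)\le\lceil u\rceil$ by 1.6. So the claim holds here too.

By 1.7 we conclude that
$$\mu(B_W)\le\frac{2b}{\ell-1}=\frac{4g_W}{\ell-1}+4\le2g_W .\qquad∎$$

**5.4 Proposition.** *Let $\ell=2$, and let $X$ be generic of genus $g\ge10$. Then every $C_W$ has genus at most $g+1$, and one of these curves is nearly generic of genus at least $g-5$.*

*Proof.* We have $h\le g_W+1\le g+1$. The generic Jacobian is simple [Ko], so $g_W=g$ for some $W$. For this $W$ we have $b=2g+2-2h$. By 5.1 and (1), $3g-3\le\mu(C_W)+b$. Hence
$$\mu(C_W)\ge g+2h-5\ge3h-6 .$$
Since $\mu(C_W)\le3h$, we also get $h\ge g-5$. ∎

## 6. Functions on the generic curve

**6.1 Proof of Theorem B.** Part (i) follows from 3.4. For (ii), assume that $g$ is large and that $f$ is not full. We must find a non-abelian composition factor whose degree $m$ satisfies $\log m\gg g^{1/10}$.

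*The non-affine case.* Suppose that $G$ has a non-abelian minimal normal subgroup $T^t$, with $T$ of degree $m$. This subgroup is transitive, and $t\le\log_2n$ by the O'Nan–Scott theorem. By 3.4 we have $g\ll\log^2n$. So 4.3 gives
$$\log n\ll(\log m+\log\log n)^5 .$$
Since $n$ is large, it follows that $\sqrt g\ll\log n\ll\log^5m$.

*The affine case.* Otherwise $G=A\rtimes H$ as in 5.2, and $\ell=2$ by 5.3. Identify the hyperplanes of $A$ with the non-zero vectors $v$ of the dual space $A^\vee$. By 5.4, there is a vector $v_0$ such that $C=C_{v_0}$ is nearly generic of genus $h\ge g-5$. In particular $H\ne1$.

Let $N$ be a minimal normal subgroup of $H$. Since $H$ acts faithfully and irreducibly on $A^\vee$, the group $N$ fixes no non-zero vector. Hence $N$ is not a $2$-group, and $H_{v_0}\ne H_{v_0}N$.

Choose $H_1\subseteq H_{v_0}N$ containing $H_{v_0}$ as a maximal subgroup. The cover
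$$f':C\longrightarrow Y/(A\rtimes H_1)$$
is indecomposable. By 1.2 its target is rational, and its degree $n'$ satisfies
$$(h-1)/2\le n'\le|Nv_0| .$$
The image of $N\cap H_1$ is a transitive normal subgroup of the monodromy group of $f'$. If $N$ were abelian, that monodromy group would be affine of odd degree, contrary to 5.3. So $N=T^t$, with $T$ non-abelian simple of some degree $m$.

Put $\Lambda=\log(m(g+2))$. By 5.4, we can apply 4.3 to the action of $H$ on $Y/A$ and to each stabilizer $H_v$. This gives
$$\log|Nv|\ll(\Lambda+\log t)^5\qquad\text{for all }v\in A^\vee .$$

The group $N$ contains an elementary abelian subgroup of odd order and rank $\rho$, where $\rho=t\lfloor m/3\rfloor$ if $T=A_m$, and $\rho=t$ otherwise. This subgroup has a regular orbit on $A^\vee$: decompose $A^\vee$ into irreducible summands, and take a non-zero vector in each. Hence
$$t\le\rho\ll(\Lambda+\log t)^5,$$
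and therefore $\rho\ll\Lambda^5$. It follows that
$$\log n'\ll\Lambda^5,\qquad\log|N|\ll\rho\log^2m\ll\Lambda^7 .$$

If $f'$ is not full, then 3.4 gives $\sqrt h\ll\Lambda^5$. If $f'$ is full, then $|N|\ge n'!/2$, so $h\ll\Lambda^7$. In both cases $\Lambda\gg g^{1/10}$. Since $g$ is large, $\log m\gg g^{1/10}$. ∎

**6.2 Proof of Theorem C.** If $g\le2d-2$, every curve of genus $g$ has a non-constant function of degree at most $d$ [KL].

Conversely, let $X$ be generic and $d$-solvable by means of the function $x$. Write $x=x_1^{p^e}$ with $x_1$ separating. After adjoining $x_1$ to every field of the tower, we may assume that $x$ itself is separating.

Let $\mathcal C$ be the class of finite groups all of whose non-abelian simple subquotients have degree at most $d$. It contains the solvable groups, and it is closed under subgroups, quotients and extensions.

It also contains $S_d$. Indeed, given a non-abelian simple subquotient $T$, choose a minimal subgroup of $S_d$ that surjects onto $T$. The stabilizer of a point moved by this subgroup maps onto a proper subgroup of $T$, of index at most $d$.

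Hence the automorphism group of the normal closure of the tower lies in $\mathcal C$, and so does the monodromy group of $x$. Factor $x$ through an indecomposable cover $f:X\to C$. By 1.2, $C$ is rational and $n=\deg f\ge g/2+1$. The monodromy group of $f$ is a subquotient of that of $x$, so it lies in $\mathcal C$.

Suppose that $g>2d-2$. After enlarging $g_0$, we have $d\le g\le\exp(cg^{1/10})$. So $f$ is full by Theorem B(ii). Then $A_n\in\mathcal C$, and $d\ge n\ge g/2+1$. This is a contradiction. ∎
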